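\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}

\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\newcommand{\bPGL}{\mathbf{PGL}}
\newcommand{\st}[1]{{}^*\!{#1}}
\newcommand{\CB}{\mathcal B}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
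\newcommand{\CP}{\mathcal P}
\newcommand{\sub}{\subseteq}
\renewcommand{\phi}{\varphi}

\title[Multiplicative groups of division rings]{Abstract homomorphisms of multiplicative groups of division rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be a noncommutative division algebra, finite dimensional over its centre. We show that the abstract group $D^\times$ determines $D$ up to isomorphism or anti-isomorphism. More generally, we describe all homomorphisms with Zariski dense image from the multiplicative group of any division ring to an adjoint simple algebraic group.

This gives a Borel--Tits theorem for the anisotropic groups $\PGL_1(D)$, over every field and in every characteristic.
\end{abstract}

\maketitle

\section{Introduction}

This article determines the abstract homomorphisms from the multiplicative group of a division ring to a simple algebraic group. The model for such a statement is the theorem of Borel and Tits \cite{BT}, according to which a homomorphism with dense image between simple groups is, when the source is isotropic, essentially a field embedding followed by an isogeny. Their proof runs through unipotent elements, and what happens for anisotropic groups is an old question (see the problem list \cite{JWW}). The most basic anisotropic groups are the groups $\PGL_1(D)$, for $D$ a division algebra. For them the question contains the case $m=1$ of the classical isomorphism problem for $\GL_m(D)$, studied for $m\ge 2$ by Dieudonn\'e and Hua \cite{Dieu}: does the group $D^\times$ determine $D$?

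We need some terminology. For a central simple $k$-algebra $B$, let $\bPGL_B$ be the adjoint group whose $k$-points are $B^\times/k^\times$. Let $D$ be a division ring with centre $k$, let $G\le D^\times$, and let $H$ be an absolutely simple adjoint group over a field $F$. A homomorphism $\rho:G\to H(F)$ is \emph{standard} if $1<[D:k]<\infty$ and there are an embedding $\phi:k\to F$ and an $F$-isomorphism $\beta:\bPGL_{D\otimes_\phi F}\to H$ with $\rho(a)=\beta([a\otimes 1])$ for all $a\in G$. A \emph{valuation ring} of $D$ is a conjugation invariant subring $\CO$ which contains $x$ or $x^{-1}$ for each $x\neq 0$. We allow $\CO=D$, and write $\bar D$ for the residue division ring.

Our main result is:

\begin{thmA}
Let $D$ be a division ring, $H$ an absolutely simple adjoint group over a field $F$, and $\rho:D^\times\to H(F)$ a homomorphism with Zariski dense image. Then $D$ has a valuation ring $\CO$ for which one of the following holds.
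\begin{enumerate}
\item $\rho$ factors through the value group $D^\times/\CO^\times$.
\item There is a standard $\bar\rho:\bar D^\times\to H(F)$ with the following property: conjugation by any $a\in D^\times$ induces on $\bar D$ conjugation by some $c\in\bar D^\times$, and $\rho(a)=\bar\rho(c)$.
\end{enumerate}
If $D$ is finite dimensional over its centre then (2) holds.
\end{thmA}

No valuation is needed when the kernel is central, and in that case $D^\times$ can be replaced by a smaller group. Call $G\le D^\times$ \emph{thick} if every finite subset of $D$ has an additive translate contained in $G$. For instance, subgroups of finite index in an infinite $D^\times$ are thick.

\begin{thmB}
Let $D,H,F$ be as above and let $G\le D^\times$ be thick. Every homomorphism $\rho:G\to H(F)$ with Zariski dense image, whose kernel lies in the centre of $D$, is standard.
\end{thmB}

The closest earlier results over general fields are due to Weisfeiler, who treated forms of $\PGL_2$, that is, quaternion algebras \cite{W1}, and groups which split over a quadratic extension \cite{W3}. Other results on anisotropic groups depend on special properties of the ground field: see \cite{W2} and \cite{BP} for real closed fields, \cite{Pink} for compact groups over local fields, and \cite{Mar} for global fields. As far as we know, the case of division algebras of degree at least $3$ over an arbitrary field was open.

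Our method is adapted from the classification by Hasson and Peterzil \cite{HP} of the fields interpretable in real closed valued fields. Having no coordinates on the field as a whole, they take a subset of maximal dimension among those which can be coded in a well understood sort. Maximality makes this set locally stable under translation and multiplication. Its germ is then an additive group invariant under scalars, from which the field is recovered, and a known classification of definable fields ends the proof. For us the well understood sort is the algebraic closure $K$ of $F$, and the classification used at the end is Poizat's \cite{Poi1}.

In more detail, we proceed as follows. The only trace of addition that we use is that $y$ commutes with $y+1$. In Section 3 we deduce from it that, for suitably generic $x$, the whole function $d\mapsto\rho(x+d)$ is coded by the pair $(\rho(x),\rho(x+1))$. In Section 4 we take the types of such pairs which have maximal dimension. There are finitely many, so the affine group of $D$ acts on them by germs of definable maps. The translations give a definable abelian group invariant under multiplication by $G$, and this group is a ring through which $\rho$ factors. Section 5 descends from $K$ to $F$. The coding fails only if $\rho(x+1)=\rho(x)$ too often, and in Section 6 we show that this is always explained by a valuation.

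Here are three consequences.

\begin{cor}\label{iso}
Let $D$ be a noncommutative division algebra, finite dimensional over its centre $k$, and let $D'$ be any division ring, with centre $k'$. Every isomorphism $D'^\times/k'^\times\to D^\times/k^\times$ is induced by a ring isomorphism, or by a ring anti-isomorphism composed with inversion. In particular:
\begin{enumerate}
\item $D'^\times\cong D^\times$ if and only if $D'$ is isomorphic to $D$ or to $D^{op}$;
\item $D'^\times\equiv D^\times$ if and only if $D'$ is elementarily equivalent to $D$ or to $D^{op}$.
\end{enumerate}
\end{cor}
\begin{proof}
The field $k$ is infinite, so $D^\times/k^\times$ is dense in $\bPGL_D$. By Theorem B the given isomorphism is standard, say with data $\phi:k'\to k$ and $\beta$. Fix a noncentral $b\in D'$. For all but finitely many $t\in k$ the element $1\otimes 1+b\otimes t$ is invertible, and so by surjectivity it is a scalar multiple of some $a\otimes 1$. This forces $t\in\phi(k')$. Thus $\phi$ is onto. An isomorphism $\bPGL_{D'}\to\bPGL_D$ comes from an isomorphism or anti-isomorphism of algebras \cite[\S 26]{KMRT}, which proves the first assertion. Since $k^\times$ is the centre of $D^\times$, (1) follows. Applying (1) to ultrapowers gives (2), by the Keisler--Shelah theorem.
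\end{proof}

\begin{cor}\label{linear}
If the multiplicative group of a division ring $D$ embeds in $\GL_m$ of a field, then $D$ is finite dimensional over its centre.
\end{cor}
\begin{proof}
We may assume that $D$ is not commutative. Solvable subnormal subgroups of $D^\times$ are central, and two noncentral subnormal subgroups have noncentral intersection \cite[\S 14.4]{Scott}. Let $G$ be the intersection of $D^\times$ with the identity component of its Zariski closure. By Lemma \ref{examples}, $G$ is thick. Hence $D=G-G$, so $G$ is noncentral and therefore not solvable. Let $\rho_1,\dots,\rho_r$ be the maps from $G$ to the adjoint simple quotients of that identity component. The intersection of their kernels is solvable, hence central. So one of the kernels is central, and Theorem B applies.
\end{proof}

\begin{cor}\label{SL}
Let $D$ be a division algebra of degree $n\geq 2$ over its centre $k$. Assume that $\Nrd(D^\times)/k^{\times n}$ is finite, or that $k$ is large and $n\neq 0$ in $k$. Then every homomorphism $\SL_1(D)\to H(F)$ with dense image and central kernel is standard.
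\end{cor}
\begin{proof}
The homomorphism kills the centre, so it extends to $k^\times\SL_1(D)$, trivially on $k^\times$. This group is thick by Lemma \ref{examples}.
\end{proof}

\begin{remark*}
\begin{enumerate}
\item Both cases of Theorem A occur. For (2), let $\mathbb H$ be the real quaternions and let $\mathbb H((t))^\times$ act on its residue ring. For (1), take Malcev--Neumann series over an ordered free group, and a dense representation of that free group.
\item Several further ideas are borrowed. Attaching an algebraic ring to an abstract representation is due, for elementary matrix groups and Chevalley groups, to Kassabov and Sapir \cite{KS} and to I.~Rapinchuk \cite{Rap}. Additively invariant measures were applied to multiplicative subgroups by Bergelson and Shapiro \cite{BS}. The construction of valuations from multiplicative subgroups follows Arason, Elman and Jacob \cite{AEJ}; for finite quotients of $D^\times$ compare \cite{RSS}.
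\item We do not settle the case of $\SL_1(D)$ over an arbitrary field, nor that of anisotropic groups of other types.
\end{enumerate}
\end{remark*}

\section{Centralizers and germs over an algebraically closed field}

\emph{From now on $K$ is an algebraically closed field and $H$ is an adjoint simple group over $K$. The word ``definable'' always refers to the pure field $K$, with parameters.}

We identify $H$ with $H(K)$, write $Z(h)$ for the centralizer of $h$ in $H$, and put $x^g=g^{-1}xg$. An element is \emph{strongly regular} if its centralizer is a maximal torus. A point of $H^l$ in an extension field is \emph{generic over $L$} if it lies in no proper closed subset defined over $L$. If $L$ is not mentioned then $L=K$.

We use the following standard results.

\begin{fact}\label{facts}
\begin{enumerate}
\item $H(K)$ is a nonabelian simple group. The strongly regular elements form a dense open set. If $T$ is a maximal torus, only finitely many groups occur as $Z(t)$ for $t\in T$, each generated by $T$, some root subgroups and some Weyl group representatives \cite{St1,St2}.
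\item Every abstract isomorphism $\PGL_n(K)\to H(K)$ is an automorphism of $K$, applied to the entries, followed by an isomorphism of algebraic groups \cite{BT}.
\item Every infinite definable division ring is definably isomorphic to $K$ \cite{Poi1}, \cite[Chapters 3 and 4]{Poi2}.
\end{enumerate}
\end{fact}

\begin{lemma}\label{cent}
Let $L\supseteq K$ be algebraically closed, let $1\ne h\in H(L)$, and let $g\in H$ be generic over $L$.
\begin{enumerate}
\item $T^g\cap Z(h)=1$ for every maximal torus $T$ defined over $K$.
\item $Z(g)\cap Z(h)=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that $t^g$ commutes with $h$, where $1\neq t\in T$. Then $ghg^{-1}\in Z(t)$. By Fact \ref{facts}(1), $Z(t)$ is a proper closed subgroup defined over $K$. Since $g$ is generic over $L$, it contains the whole conjugacy class of $h$. This contradicts simplicity.

(2) All points generic over $L$ have the same type over $L$. One of them is $t^{g'}$, for $(t,g')$ generic in $T\times H$ over $L$. Its centralizer is $T^{g'}$, so (1) applies.
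\end{proof}

\subsection{Definable groups of germs}
Let $Y$ be a nonempty affine algebraic set over $K$ whose components all have the same dimension. A definable subset of $Y$ is \emph{large} if its complement has smaller dimension. Let $\CB(Y)$ be the group of definable bijections between large subsets of $Y$, two bijections being identified if they agree on a large set. Its elements are called \emph{germs}.

A subset of $\CB(Y)$ is \emph{definable} if it is the set of germs of a definable family of such bijections. Dimension is definable in families, so equality of germs is a definable equivalence relation on any such family. A definable subset of $\CB(Y)$ is therefore a definable quotient, and has a dimension and a Morley degree. Finite unions, intersections, products and inverses of definable subsets are definable, and so are the group operations restricted to them.

The next lemma is a familiar stabilizer argument from the circle of Weil's group chunk theorem (compare \cite[Chapter 5]{Poi2}).

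\begin{lemma}\label{hull}
Let $\Lambda$ be a subgroup of $\CB(Y)$ which is contained in a definable set. Then there is a smallest definable subgroup containing $\Lambda$, its \emph{hull}. The hull is contained in $XX^{-1}$ for every definable $X\supseteq\Lambda$.
\end{lemma}
\begin{proof}
Given $X$, choose a definable $X_0$ with $\Lambda\sub X_0\sub X$ of least dimension and, subject to that, of least degree. With the convention $\dim\emptyset=-1$, let
\[
\Sigma=\{g\in\CB(Y):\dim(gX_0\,\triangle\, X_0)<\dim X_0\}.
\]
This is a subgroup. It is contained in $X_0X_0^{-1}$, and hence it is definable. If $g\in\Lambda$ then $gX_0\cap X_0$ contains $\Lambda$, so it has the same dimension and degree as $X_0$ and $gX_0$. Thus $\Lambda\le\Sigma$. The descending chain condition for definable subgroups of $\Sigma$ now gives the hull.
\end{proof}

\section{Thick subgroups and free elements}

Recall that a field $k$ is \emph{large} if every curve over $k$ with a smooth $k$-point has infinitely many $k$-points.

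\begin{lemma}\label{examples}
Let $D$ be an infinite division ring with centre $k$.
\begin{enumerate}
\item Every subgroup of finite index in $D^\times$ is thick.
\item If $D$ has finite degree $n$, $k$ is large and $n\ne0$ in $k$, then $k^\times\SL_1(D)$ is thick.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E\sub D$ be finite.

(1) Let $g_1,\dots,g_r$ represent the left cosets of the subgroup $G$. By Turnwald's theorem \cite{Turn}, for each finite $E'\sub D$ there is $c\in D^\times$ with $1+cE'\sub G$. Apply it to $E'=\bigcup_j g_jE$, and choose $j$ with $c^{-1}\in g_jG$. Then $c^{-1}+g_jE\sub g_jG$, so $g_j^{-1}c^{-1}+E\sub G$.

(2) The curve given by $y_d^n=\Nrd(1+sd)$, for $d\in E$, is finite over the $s$-line, and is smooth at the point where $s=0$ and all $y_d=1$. So it has $k$-points with infinitely many values of $s$. For all but finitely many of these, each $s^{-1}+d$ is nonzero and its reduced norm is an $n$-th power.
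\end{proof}

\emph{Until the end of Section 5 we fix a division ring $D$ with centre $k$, a thick subgroup $G$ containing $k^\times$, and a homomorphism $\rho:G\to H(K)$ with dense image.}

Then $D$ is infinite, $D=G-G$, and $\rho(k^\times)=1$ because $H$ has trivial centre. We first show that a proper closed subset of $H$ can be avoided along an additive translate of any finite set.

\begin{lemma}\label{avoid}
Let $E\sub D$ be finite and let $V\subsetneq H$ be closed. There is $x\in D$ such that $x+E\sub G$ and $\rho(x+E)\cap V=\emptyset$.
\end{lemma}
\begin{proof}
We may assume that $E\neq\emptyset$. The group $(D,+)$ is abelian, and by thickness its F\o lner sets can be translated into $G$. An ultralimit gives a finitely additive, translation invariant probability measure $\mu$ on all subsets of $D$ with $\mu(G)=1$.

Using density, choose $g_1,g_2,\ldots\in G$ inductively so that $\rho(g_j)V$ contains no irreducible component of a nonempty intersection of earlier sets $\rho(g_i)V$. Each new set then lowers the dimension of such an intersection, so every point of $H$ lies in at most $\dim H$ of the sets $\rho(g_i)V$.

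Put $W=\rho^{-1}(V)$. We get $\sum_i\mu(g_iW)\le\dim H$, so $\mu(gW)<1/|E|$ for some $g\in G$. By translation invariance there is $y\in D$ with $y+gE\sub G\setminus gW$. Take $x=g^{-1}y$.
\end{proof}

Let $\CM$ be the two-sorted structure $(D,K,G,\rho)$, and let $\st\CM$ be an $|\CM|^+$-saturated elementary extension. We keep the name $\rho$ for the map $\st G\to H(\st K)$.

\begin{definition}
An element $x\in\st D$ is \emph{free} if for every $d\in D$ we have $x+d\in\st G$ and $\rho(x+d)$ is generic in $H$ over $K$.
\end{definition}

The free elements are the realizations of a partial type over $\CM$, and this type is consistent by Lemma \ref{avoid}. The group
\[
\Delta=\{x\mapsto axb+d:\ a,b\in G,\ d\in D\}
\]
preserves the set of free elements, since $axb+d+e=a(x+a^{-1}(d+e)b^{-1})b$.

The following observation is the basis of the proof.

\begin{lemma}\label{two}
Let $d,e_1,e_2\in D$. Assume that $d-e_1,d-e_2\in G$, and that the elements $h_i=\rho(d-e_i)$ are distinct. If $x$ is free then $\rho(x+d)$ is the unique $y\in H(\st K)$ such that
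\[
h_i^{-1}y\ \text{ commutes with }\ h_i^{-1}\rho(x+e_i)\qquad\text{for } i=1,2.
\]
\end{lemma}
\begin{proof}
We have $(d-e_i)^{-1}(x+d)=(d-e_i)^{-1}(x+e_i)+1$, so $\xi=\rho(x+d)$ is a solution. The elements $h_i^{-1}\xi$ and $h_i^{-1}\rho(x+e_i)$ are generic and commute, so they have the same centralizer, a maximal torus $T_i$.

If $y$ is any solution then $\xi^{-1}y=(h_i^{-1}\xi)^{-1}(h_i^{-1}y)\in T_i$ for $i=1,2$. So $\xi^{-1}y$ commutes with $h_1^{-1}\xi$ and with $(h_1^{-1}\xi)(h_2^{-1}\xi)^{-1}=h_1^{-1}h_2$. By Lemma \ref{cent}(2), $y=\xi$.
\end{proof}

To apply the lemma we need a supply of pairs with $h_1\neq h_2$. Let
\[
R=\{x\in G:\ x-1\in G\text{ and }\rho(x-1)=\rho(x)\}.
\]
We call $\rho$ \emph{nondegenerate} if $\rho(R)$ is not dense in $H$. This holds when $\ker\rho=k^\times$: in that case $x\in R$ implies $1-x^{-1}\in k$, so $\rho(x)=1$.

For free $x$ we write
\[
\pi(x)=(\rho(x),\rho(x+1))\in H(\st K)^2.
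\]
The two coordinates commute. If $\rho$ is nondegenerate they are distinct, because $\rho(x+1)$ is generic and so $x+1\notin\st R$.

\begin{proposition}\label{code}
Assume that $\rho$ is nondegenerate. There is a definable family of partial maps $H^2\to H^2$ which contains, for each $\gamma\in\Delta$, a map $f_\gamma$ defined over $K$ such that $\pi(\gamma x)=f_\gamma(\pi(x))$ for all free $x$.
\end{proposition}
\begin{proof}
Fix $d\in D$. By Lemma \ref{avoid} there is $e\in D$ such that
\[
e+\{-1,\,0,\,1,\,-d,\,1-d\}\sub G\setminus R.
\]
We apply Lemma \ref{two} three times. Since $\rho(e)\neq\rho(e-1)$, it computes $\rho(x+e)$ from $\pi(x)$. Since $\rho(e+1)\ne\rho(e)$, it computes $\rho(x+e+1)$ from $\pi(x)$. Since $\rho(d-e)\ne\rho(d-e-1)$, it computes $\rho(x+d)$ from these two values. Hence a single formula, with parameters in $H(K)$ depending only on $d$, computes $\rho(x+d)$ from $\pi(x)$ for all free $x$.

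If $\gamma x=axb+d$, each coordinate of $\pi(\gamma x)$ has the form $\rho(a)\rho(x+d')\rho(b)$ with $d'\in D$ depending only on $\gamma$. The result follows.
\end{proof}

\section{Types of maximal dimension}

\emph{In this section and the next, $\rho$ is nondegenerate.}

Let $\CP$ be the set of types over $K$, in the language of fields, of the pairs $\pi(x)$ with $x$ free. By compactness $\CP$ is a nonempty closed set of types. It therefore has only finitely many members of maximal dimension. Let $Y\sub H^2$ be the union of the irreducible varieties of which they are the generic types. Every $(u,w)\in Y$ satisfies $uw=wu$, and $u\ne w$ on a large subset of $Y$.

For free $x$, the pairs $\pi(x)$ and $\pi(\gamma x)$ are interdefinable over $K$ by means of $f_\gamma$ and $f_{\gamma^{-1}}$. So $\Delta$ acts on $\CP$ preserving dimension, and it permutes the types of maximal dimension. It follows that $f_\gamma$, restricted to
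\[
\{y\in Y: f_\gamma(y)\in Y,\ f_{\gamma^{-1}}(f_\gamma(y))=y\},
\]
is a bijection between large subsets of $Y$. Passing to germs gives a homomorphism $\Delta\to\CB(Y)$. By Proposition \ref{code} its image lies in a definable set, so all subgroups of the image have hulls.

Write $\theta(d)$, $l_a$ and $r_b$ for the germs attached to $x\mapsto x+d$, $x\mapsto ax$ and $x\mapsto xb$. Then
\[
l_a\theta(d)l_a^{-1}=\theta(ad),\qquad r_b\theta(d)r_b^{-1}=\theta(db).
\]
Let $A$ be the hull of $\theta(D)$ and let $M$ be the hull of $\{l_a:a\in G\}$. Inside the hull of the image of $\Delta$, centralizers are definable, and so are normalizers of definable subgroups. Hence $A$ is abelian, it is normalized by $M$ and by every $r_b$, and $M$ commutes with every $r_b$. We write $A$ additively. The germ $\theta(1)$ sends $(u,w)$ to a pair with first coordinate $w$, so $A\neq 0$.

\subsection{The ring structure}
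Let $\CE$ be the ring of definable endomorphisms of $A$ which commute with conjugation by all the $r_b$. Conjugation by $m\in M$ is a unit of $\CE$, which we denote by $\hat m$.

\begin{proposition}\label{ring}
The map $\ev:\CE\to A$, $f\mapsto f(\theta(1))$, is a bijection, and it makes $\CE$ a definable ring. The map $\psi_0=\ev^{-1}\circ\,\theta$ is a unital ring homomorphism $D\to\CE$ with $\psi_0(a)=\hat l_a$ for $a\in G$. The ring $\CE$ is left Artinian, and its left ideals are definable.
\end{proposition}
\begin{proof}
If $f(\theta(1))=0$ then $f(\theta(b))=0$ for all $b\in G$. Since $D=G-G$, the definable group $\ker f$ contains $\theta(D)$, so $f=0$. Thus $\ev$ is injective.

Consider the definable family $\CF=\{\hat m_1-\hat m_2:m_1,m_2\in M\}\sub\CE$. The definable set $\ev(\CF)$ contains $\theta(G-G)=\theta(D)$. By Lemma \ref{hull}, $A=\ev(\CF)-\ev(\CF)$. So $\ev$ is onto and $\CE=\CF-\CF$ is a definable family, on which composition is definable.

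The map $\psi_0$ is additive. It agrees with $a\mapsto\hat l_a$ on $G$, so it is unital and multiplicative on $G$, and hence on $G-G$.

Finitely generated left ideals are definable. If $I\subsetneq I'$ are two of them then $I'/I$ is a nonzero vector space over $D$. It is therefore infinite, and $\dim I<\dim I'$. So chains of finitely generated left ideals have bounded length, which gives the last assertion.
\end{proof}

Next we recover $\rho$ from this ring. Let $\hat M=\{\hat m:m\in M\}$, a definable subgroup of $\CE^\times$.

\begin{lemma}\label{sigma}
There is a surjective homomorphism $\sigma:\hat M\to H$ with $\sigma(\psi_0(a))=\rho(a)$ for all $a\in G$.
\end{lemma}
\begin{proof}
Let $\pr:Y\to H$ be the first projection. Consider those $m\in M$ for which there is $h\in H$ with $\pr\circ\, m=h\cdot\pr$ on a large set. They form a definable subgroup, which contains each $l_a$, with $h=\rho(a)$. So this subgroup is $M$. The element $h$ is unique, and $m\mapsto h$ is a definable homomorphism $\sigma:M\to H$. Its image is closed and contains $\rho(G)$, so it is onto.

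It remains to show that $\sigma$ kills the normal subgroup $M_0=\{m:\hat m=1\}$. If not, then $\sigma(M_0)=H$ by simplicity. Given $h\in H$, choose $m\in M_0$ with $\sigma(m)=h$. The second projection is $\pr\circ\,\theta(1)$, and $m$ commutes with $\theta(1)$. So $m$ is the germ of $(u,w)\mapsto(hu,hw)$. As $Y$ is closed, this map sends all of $Y$ into $Y$.

Fix $(u,w)\in Y$ with $u\ne w$. We have shown that $hu$ commutes with $hw$ for all $h\in H$, that is, $uhw=whu$. Since $u$ and $w$ commute, this says that $w^{-1}u$ is central in $H$, a contradiction.
\end{proof}

\begin{proposition}\label{geom}
There are $n\ge 2$, a ring homomorphism $\psi:D\to M_n(K)$ with Zariski dense image, and an isomorphism of algebraic groups $\beta:\PGL_n\to H$, such that $\rho(a)=\beta([\psi(a)])$ for all $a\in G$. Moreover, $\psi$ restricts to an embedding $\phi:k\to K$ and induces an isomorphism $D\otimes_\phi K\cong M_n(K)$.
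\end{proposition}
\begin{proof}
Let $\mathfrak p_1,\dots,\mathfrak p_r$ be the maximal two-sided ideals of the Artinian ring $\CE$, and put $\hat M_i=\hat M\cap(1+\mathfrak p_i)$. The ideal $\bigcap_i\mathfrak p_i$ is nilpotent, so the group $\bigcap_i\hat M_i$ is nilpotent. This group contains the iterated commutator of the normal subgroups $\hat M_i$. If every $\sigma(\hat M_i)$ were $H$, that commutator would map onto $H$, which is impossible. So $\sigma(\hat M_i)=1$ for some $i$.

The ring $\CE/\mathfrak p_i$ is definable, simple and Artinian, and it is infinite because $D$ embeds in it. A choice of matrix units identifies it definably with a matrix ring over a definable division ring. By Fact \ref{facts}(3) it is definably isomorphic to some $M_n(K)$. Let $\psi:D\to M_n(K)$ be the map induced by $\psi_0$. Since $A$ is the hull of $\theta(D)$, no proper definable additive subgroup of $M_n(K)$ contains $\psi(D)$. So $\psi(D)$ is Zariski dense.

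The set $\psi(G)$ is dense as well. Indeed, for each $\delta$ there is a finite $E\sub D$ such that no nonzero polynomial of degree at most $\delta$ vanishes on $\psi(E)$. The same is then true of every translate of $\psi(E)$, and one of these lies in $\psi(G)$.

The image of $\hat M$ in $\GL_n(K)$ is a closed subgroup containing $\psi(G)$, so it is $\GL_n(K)$. Thus $\sigma$ induces a surjection $\GL_n(K)\to H(K)$. It follows that $n\ge2$, and that we get an isomorphism $\PGL_n(K)\to H(K)$. Apply Fact \ref{facts}(2) and absorb the field automorphism into $\psi$. This gives $\beta$.

Finally, $\psi(k)$ commutes with a dense set, so it consists of scalars. The algebra $D\otimes_\phi K$ is simple and maps onto $M_n(K)$, so this map is an isomorphism.
\end{proof}

\section{The field of definition}

\begin{theorem}\label{nondeg}
Assume that $H$ is defined over a field $F$ with algebraic closure $K$, and that the nondegenerate homomorphism $\rho$ takes values in $H(F)$. Then $\rho$ is standard.
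\end{theorem}
\begin{proof}
Take $n,\psi,\phi,\beta$ from Proposition \ref{geom}, so that $[D:k]=n^2$. It suffices to show that $\phi(k)\sub F$. For then $\beta$ is a $K$-isomorphism $\bPGL_{D\otimes_\phi F}\to H$ which sends a dense set of $F$-points to $F$-points, and so it is defined over $F$.

Let $k_0=\phi^{-1}(F)$ and $\tau(a)=\Trd(a)\Trd(a^{-1})$. For $a\in G$, the trace of $\rho(a)$ in the adjoint representation is $\phi(\tau(a))-1$. Hence $\tau(G)\sub k_0$. On $\GL_n$ the differential of $\tau$ is
\[
d\tau_a(b)=\tr\bigl(b\,(\tr(a^{-1})\cdot 1-\tr(a)\,a^{-2})\bigr),
\]
which is nonzero whenever $\tr(a)\ne0$ and $a^2$ is not a scalar. In particular $\tau$ is not constant, so by density $k_0$ is infinite.

Let $s\in k$. Choose distinct $t_0=0,t_1,\dots,t_{2n}\in k_0$ and a $k$-basis $(b_i)$ of $D$. By Lemma \ref{avoid} there is $x\in G$ with $d\tau_x\ne0$ such that all the elements $x+t_jb_i$ and $x+t_jsb_i$ lie in $G$. Fix $i$ with $d\tau_x(b_i)\neq0$, and let $b$ be $b_i$ or $sb_i$.

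The rational function $t\mapsto\tau(x+tb)$ is a quotient $P_0/Q_0$ of polynomials over $k$ of degree at most $n$, where $Q_0=\Nrd(x+tb)$ vanishes at no $t_j$. Its values at the $t_j$ lie in $k_0$. By linear algebra there are $P,Q\in k_0[t]$ of degree at most $n$, not both zero, with $P(t_j)=\tau(x+t_jb)Q(t_j)$ for all $j$. Then $PQ_0-P_0Q$ has $2n+1$ roots, so it is zero. Hence $Q\ne 0$ and $P_0/Q_0\in k_0(t)$.

Taking the derivative at $0$ gives $d\tau_x(b)\in k_0$. So both $d\tau_x(b_i)$ and $s\,d\tau_x(b_i)$ lie in $k_0$, and therefore $s\in k_0$.
\end{proof}

\section{The valuation attached to a homomorphism}

\emph{In this section $G=D^\times$ and $\rho:D^\times\to H(K)$ has dense image, but may be degenerate.}

Let $N=\ker\rho$, a group containing $k^\times$. We now have
\[
R=\{x\in D^\times:1-x^{-1}\in N\}.
\]
Put $S=D^\times\setminus R$. Both sets are invariant under conjugation. The identity $1-x=-x(1-x^{-1})$ shows:
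\begin{equation}\label{star}
\text{if } x\in R\text{ and }x^{-1}\in R\text{ then }x\in N.
\end{equation}
Let $O_0$ be the submonoid of $D^\times$ generated by $S$. For a monoid $O\sub D^\times$ we write $O^\times$ for its group of units.

\begin{proposition}\label{val}
There is a valuation ring $\CO$ of $D$, with maximal ideal $\mathfrak m$, such that $1+\mathfrak m\sub N$ and one of the following holds:
\begin{enumerate}
\item $\CO^\times\sub N$;
\item $\CO^\times\not\sub N$ and $\CO=O_0\cup\{0\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first find a conjugation invariant monoid $O\supseteq O_0$ which is \emph{total}, meaning that it contains $x$ or $x^{-1}$ for each $x\in D^\times$. By (\ref{star}), $O_0$ already contains $x$ or $x^{-1}$ when $x\notin N$.

\medskip
\noindent\emph{Case I: there is $u\in O_0^\times\setminus N$.} Take $O=O_0$. If $x\in N$ then $xu\notin N$, so $O_0$ contains $xu$ or its inverse. Hence it contains $x$ or $x^{-1}$.

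\medskip
\noindent\emph{Case II: $O_0^\times\sub N$.} Let $P=O_0\setminus N$. For $x\notin N$, exactly one of $x,x^{-1}$ lies in $O_0$ and at least one lies in $S$. Thus
\begin{equation}\label{P}
\text{for }x\notin N:\qquad x\in P\iff x^{-1}\notin S\iff 1-x\in N.
\end{equation}
Let $Q=\{x\in N:xP\sub P\}$ and $O=P\cup Q$. This set is invariant under conjugation and contains $O_0$. It is a monoid, since $PP\sub O_0$, $PQ=QP\sub P$ and $QQ\sub Q$. Also $O^\times\sub N$.

To see that $O$ is total, suppose that $x\in N$ and $a,b\in P$ satisfy $xa\notin P$ and $x^{-1}b\notin P$. Then $a^{-1}x^{-1}$ and $b^{-1}x$ lie in $P$, and so does the conjugate $xb^{-1}$ of the latter. Hence $a^{-1}=(a^{-1}x^{-1})(xb^{-1})b\in O_0$, a contradiction.

\medskip
In both cases $D^\times/O^\times$ is an ordered group, which we write additively although it need not be abelian. Let $v$ be the quotient map, so that $O=\{x:v(x)\ge0\}$. Ordered groups are torsion free, so $v(-1)=0$. If $v(m)>0$ then $-m^{-1}\notin S$. Therefore
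\begin{equation}\label{one}
v(m)>0\ \Longrightarrow\ 1+m\in N.
\end{equation}
Writing $b=c(1-c^{-1}a)$, and likewise for $a$, we deduce for nonzero $a,b,c$:
\begin{equation}\label{ultra}
c=a+b\ \text{ and }\ v(c)<\min(v(a),v(b))\ \Longrightarrow\ \rho(a)=\rho(b)=\rho(c).
\end{equation}

It remains to prove that $\CO=O\cup\{0\}$ is closed under addition. Suppose that it is not. After dividing by the summand of smaller value we have $c=1+b$ with $v(b)\ge0>v(c)$. By (\ref{ultra}), $b,c\in N$.

In Case I, let $u$ be any element of $O^\times\setminus N$. The elements $1+u$ and $b-u$ are nonzero, and by (\ref{ultra}) their values are nonnegative. Their sum is $c$, so (\ref{ultra}) gives $1+u\in N$. The same applies to $u^{-1}$. But then $u=(1+u)(1+u^{-1})^{-1}\in N$, a contradiction.

In Case II, let $x\in P$, so that $v(x)>0$. Applying (\ref{ultra}) to $1=(1-x)+x$ shows that $v(1-x)\le0$. Hence $v((1-x)^{-1}bx)>0$, and (\ref{one}) gives
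\[
1-cx=(1-x)\bigl(1-(1-x)^{-1}bx\bigr)\in N.
\]
As $cx\notin N$, we get $cx\in P$ from (\ref{P}). Thus $c\in Q$, contradicting $v(c)<0$.
\end{proof}

We now show that this valuation accounts for all degeneracy. The first step is a rule for multiplying elements of $R$.

\begin{lemma}\label{rule}
Let $b\in R$ and $a\in D\setminus\{0,1\}$. If $Z(\rho(ab))\cap Z(\rho(a-1))=1$ then $ab\in R$.
\end{lemma}
\begin{proof}
Every element of $H$ has a nontrivial centralizer, so $ab\neq1$. The element $z=(ab)^{-1}(ab-1)$ commutes with $ab$. Since $ab-1=a(b-1)+(a-1)$, the element
\[
z'=(a(b-1))^{-1}(ab-1)
\]
commutes with $(a(b-1))^{-1}(a-1)$. As $\rho(b-1)=\rho(b)$, we have $\rho(z')=\rho(z)$, and this element commutes with $\rho(ab)^{-1}\rho(a-1)$. So $\rho(z)$ commutes with both $\rho(ab)$ and $\rho(a-1)$. Hence $z\in N$, which means that $ab\in R$.
\end{proof}

\begin{proposition}\label{trivial}
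If $O_0=D^\times$ then $\rho$ is nondegenerate.
\end{proposition}
\begin{proof}
We work in $\st\CM$, where (\ref{star}) and Lemma \ref{rule} remain true. Call a tuple from $\st D^\times$ generic if its image under $\rho$ is generic over $K$. Such tuples exist in every length, by density.

\medskip
\noindent\textbf{Claim.} If $y\in\st R$ is generic then $by\in\st R$ for every $b\in D^\times$.

\smallskip
The element $by$ is again generic, and $S^{-1}$ generates $D^\times$ as a monoid. So we may assume that $b^{-1}\in S$ and $b\neq1$. Then $\rho(b-1)$ is a nontrivial element of $H(K)$, and Lemmas \ref{cent}(2) and \ref{rule} apply. This proves the claim.

\medskip
Call a sequence $(a_1,\dots,a_l)$ in $D^\times$ \emph{good} if for every generic tuple $(g_1,\dots,g_l)$ the product $a_1^{g_1}\cdots a_l^{g_l}$ is generic and lies in $\st R$. If $(a_1,\dots,a_l)$ is good then so is $(b,a_1,\dots,a_l)$, for any $b\in D^\times$. Indeed,
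\[
b^{g_0}a_1^{g_1}\cdots a_l^{g_l}=\bigl(b\,a_1^{g_1g_0^{-1}}\cdots a_l^{g_lg_0^{-1}}\bigr)^{g_0}
\]
lies in $\st R$ by the claim. It is generic because $a_1^{g_1}\cdots a_l^{g_l}$ is generic over $K(\rho(g_0))$.

Assume now that $\rho(R)$ is dense, and pick $a\in R$ with $\rho(a)$ strongly regular, with centralizer $T$. For a generic tuple $(g_1,g_2,\dots)$ put $y_j=a^{g_j}\cdots a^{g_1}$. We show by induction that $y_j\in\st R$ and $\rho(y_j)\ne1$. This is clear for $j=1$. For the inductive step let $a'=a^{g_{j+1}}\in\st R$. Then $\rho(a'-1)=\rho(a')$, so by Lemma \ref{cent}(1)
\[
Z(\rho(a'y_j))\cap Z(\rho(a'-1))=Z(\rho(y_j))\cap T^{\rho(g_{j+1})}=1.
\]
Hence $\rho(y_{j+1})\neq 1$, and $y_{j+1}\in\st R$ by Lemma \ref{rule}.

Let $C$ be the conjugacy class of $\rho(a)$. The closures of the product sets $C^l$ are irreducible, and for some $l$ the closures of $C^l$ and $C^{l+1}$ have the same dimension. Then the closure of $C^l$ is invariant under left multiplication by $C^{-1}C$, so by simplicity it is $H$. Thus the constant sequence $(a,\dots,a)$ of length $l$ is good.

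It follows that the sequence consisting of $l$ copies of $a^{-1}$ followed by $l$ copies of $a$ is good. Let $z$ be the corresponding product for a generic tuple $(g_1,\dots,g_{2l})$. Then $z^{-1}$ is the corresponding product for the reversed tuple. So both $z$ and $z^{-1}$ lie in $\st R$, and $\rho(z)=1$ by (\ref{star}). This contradicts the genericity of $z$.
\end{proof}

\section{Homomorphisms of $D^\times$}

We can now assemble the two theorems. Let $K$ be the algebraic closure of $F$.

\begin{proof}[Proof of Theorem B]
Since $H$ has trivial centre, $\rho$ is trivial on $G\cap k^\times$. So it extends to the thick group $k^\times G$, with kernel $k^\times$. The extension is nondegenerate, and Theorem \ref{nondeg} applies.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $\CO$ be given by Proposition \ref{val}. If $\CO^\times\sub N$ then (1) holds. This cannot happen when $[D:k]<\infty$. Indeed, elements whose values lie in distinct cosets of $v(k^\times)$ are linearly independent over $k$. So the value group is torsion free with centre of finite index, and hence it is abelian by Schur's theorem. It then has no dense image in $H$.

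Assume now that $\CO^\times\not\sub N$, so that $\CO=O_0\cup\{0\}$. The closure of $\rho(\CO^\times)$ is a nontrivial normal subgroup of $H$, hence all of $H$. As $1+\mathfrak m\sub N$, we obtain a homomorphism $\bar\rho:\bar D^\times\to H(F)$ with dense image. In particular $\bar D$ is infinite, so $\bar D^\times$ is thick.

Let $\bar R$ and $\bar S$ be the sets attached to $\bar\rho$ as in Section 6. Each unit of $\CO$ is a product of elements of $S\sub\CO$, and these are necessarily units. If $s\in S$ is a unit then $\bar s\in\bar S$, for otherwise $1-s^{-1}$ would be a unit in $N$. So $\bar S$ generates $\bar D^\times$ as a monoid. By Proposition \ref{trivial}, $\bar\rho$ is nondegenerate, and by Theorem \ref{nondeg} it is standard.

Identify $H$ with $\PGL_n$ over $K$ so that $\bar\rho(u)=[\psi(u)]$, where $\psi:\bar D\to M_n(K)$ is as in Proposition \ref{geom}. Let $a\in D^\times$, let $\iota$ be the automorphism of $\bar D$ induced by $x\mapsto axa^{-1}$, and let $g\in\GL_n(K)$ represent $\rho(a)$. The ring homomorphisms $\psi_1=\psi\circ\iota$ and $\psi_2=g\psi g^{-1}$ satisfy $\psi_1(u)=\lambda(u)\psi_2(u)$ for $u\neq 0$, with $\lambda(u)\in K^\times$. If $u$ is not central then $1$ and $\psi_2(u)$ are linearly independent, and
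\[
1+\lambda(u)\psi_2(u)=\lambda(1+u)\,(1+\psi_2(u))
\]
gives $\lambda(u)=1$. The noncentral elements generate $\bar D$ additively, so $\psi_1=\psi_2$.

In particular $\iota$ fixes the centre of $\bar D$. By the Skolem--Noether theorem, $\iota(u)=cuc^{-1}$ for some $c\in\bar D^\times$. Then $\psi(c)^{-1}g$ commutes with $\psi(\bar D)$, so it is a scalar, and $\rho(a)=\bar\rho(c)$. This is (2).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AEJ} J. K. Arason, R. Elman and B. Jacob. Rigid elements, valuations, and realization of Witt rings. \emph{J. Algebra} 110 (1987), 449--467.

\bibitem{BP} M. Bays and Y. Peterzil. Definability in the group of infinitesimals of a compact Lie group. \emph{Confluentes Math.} 11 (2019), no.~2, 3--23.

\bibitem{BS} V. Bergelson and D. B. Shapiro. Multiplicative subgroups of finite index in a ring. \emph{Proc. Amer. Math. Soc.} 116 (1992), 885--896.

\bibitem{BT} A. Borel and J. Tits. Homomorphismes ``abstraits'' de groupes alg\'ebriques simples. \emph{Ann. of Math.} 97 (1973), 499--571.

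\bibitem{Dieu} J. Dieudonn\'e. \emph{On the automorphisms of the classical groups}, with a supplement by L.-K. Hua. Mem. Amer. Math. Soc. 2, 1951.

\bibitem{HP} A. Hasson and Y. Peterzil. Fields interpretable in real closed valued fields and some expansions. arXiv preprint, 2021.

\bibitem{JWW} D. James, W. Waterhouse and B. Weisfeiler. Abstract homomorphisms of algebraic groups: problems and bibliography. \emph{Comm. Algebra} 9 (1981), 95--114.

\bibitem{KS} M. Kassabov and M. Sapir. Nonlinearity of matrix groups. \emph{J. Topol. Anal.} 1 (2009), 251--260.

\bibitem{KMRT} M.-A. Knus, A. Merkurjev, M. Rost and J.-P. Tignol. \emph{The Book of Involutions}. Amer. Math. Soc., 1998.

\bibitem{Mar} G. A. Margulis. \emph{Discrete Subgroups of Semisimple Lie Groups}. Springer, 1991.

\bibitem{Pink} R. Pink. Compact subgroups of linear algebraic groups. \emph{J. Algebra} 206 (1998), 438--504.

\bibitem{Poi1} B. Poizat. MM. Borel, Tits, Zil'ber et le G\'en\'eral Nonsense. \emph{J. Symbolic Logic} 53 (1988), 124--131.

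\bibitem{Poi2} B. Poizat. \emph{Stable Groups}. Amer. Math. Soc., 2001.

\bibitem{RSS} A. S. Rapinchuk, Y. Segev and G. M. Seitz. Finite quotients of the multiplicative group of a finite dimensional division algebra are solvable. \emph{J. Amer. Math. Soc.} 15 (2002), 929--978.

\bibitem{Rap} I. A. Rapinchuk. Linear representations of Chevalley groups over commutative rings. \emph{Proc. Lond. Math. Soc.} 102 (2011), 951--983.

\bibitem{Scott} W. R. Scott. \emph{Group Theory}. Prentice-Hall, 1964.

\bibitem{St1} R. Steinberg. Regular elements of semisimple algebraic groups. \emph{Publ. Math. IH\'ES} 25 (1965), 49--80.

\bibitem{St2} R. Steinberg. \emph{Conjugacy Classes in Algebraic Groups}. Lecture Notes in Math. 366, Springer, 1974.

\bibitem{Turn} G. Turnwald. Multiplicative subgroups of finite index in a division ring. \emph{Proc. Amer. Math. Soc.} 120 (1994), 377--381.

\bibitem{W1} B. Weisfeiler. On abstract monomorphisms of $k$-forms of $\PGL(2)$. \emph{J. Algebra} 57 (1979), 522--543.

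\bibitem{W2} B. Weisfeiler. On abstract homomorphisms of anisotropic algebraic groups over real-closed fields. \emph{J. Algebra} 60 (1979), 485--519.

\bibitem{W3} B. Weisfeiler. Abstract isomorphisms of simple algebraic groups split by quadratic extensions. \emph{J. Algebra} 68 (1981), 335--368.

\end{thebibliography}
\end{document}
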